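# Counterexamples to the strong Heegaard gradient conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lackenby conjectured that, in finite covers of a closed hyperbolic 3-manifold, the genus of a strongly irreducible Heegaard splitting grows at least linearly with the degree. We disprove this. Our examples have abelian covers of degree $d$ with strongly irreducible splittings of genus $O(\sqrt d)$, which is optimal for regular covers. They also have irregular covers with such splittings of genus $O(\log d)$.

## 1. Introduction

A Heegaard surface is *strongly irreducible* if every compressing disk on one side meets every compressing disk on the other. Let $\chi_-^{sh}(Y)$ be the minimum of $-\chi$ over such surfaces in $Y$, or $\infty$ if there are none. The *strong Heegaard gradient* of $M$ is $\liminf\chi_-^{sh}(M')/d$, where $M'\to M$ ranges over the finite covers and $d$ is the degree.

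**Conjecture** (Lackenby, 2002 [La1]). *Every closed orientable hyperbolic 3-manifold has positive strong Heegaard gradient.*

Its companion, the Heegaard gradient conjecture, follows from Agol's virtual fibering theorem [Ag]. The strong conjecture remained open [Re]. The best previous results that I know are the following.

- The gradient is positive for the cyclic covers dual to a fixed homology class. It is also positive for families with Property $(\tau)$, such as congruence covers of arithmetic manifolds [La1].
- For regular covers, $\chi_-^{sh}(M')/\sqrt d$ is bounded away from zero [La2, Theorem 1(2)].
- For all covers, $C\chi_-^{sh}(M')\log\chi_-^{sh}(M')>\log\log d$, where $C$ depends only on $M$. This is due to Renard [Re], building on Maher [Ma].

**Theorem.** *For each integer $N\ge4$ not divisible by $3$, there are a closed orientable hyperbolic 3-manifold $M$, fibering with fiber of genus $5$, and a constant $C$ with the following properties.*

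1. *For every $n\ge3$ prime to $N$, there is a regular cover $M_n\to M$ with group $(\mathbb Z/n)^2$ and $\chi_-^{sh}(M_n)\le Cn$.*
2. *There are covers $M'\to M$ of arbitrarily large degree $d$ with $\chi_-^{sh}(M')\le C\log d$.*

*Infinitely many of these manifolds $M$ are distinct.*

So the conjecture is false, even for towers of abelian covers. Part 1 shows that Lackenby's $\sqrt d$ bound for regular covers is sharp. Part 2 shows that no power of $d$ is a lower bound for general covers. I do not know whether every closed hyperbolic 3-manifold has zero strong gradient, or whether $\log d$ is optimal.

**Method and credit.** Our proof of strong irreducibility loosely resembles the *labyrinth* idea that Rodman [Ro] used to construct critical bridge spheres. There, twisting turns the boundary of one disk into the walls of a spiral. A disjoint disk on the other side must enter the spiral, where its boundary is forced into an alternating pattern that leads to a contradiction. We borrow the name for a spiral around the binding of an open book. This spiral is local, so it persists in covers of any size.

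That twisting produces strongly irreducible splittings goes back to Casson and Gordon, who need six full twists (see the appendix of [MS]). Our examples have fewer than two, so we prove that any amount greater than one suffices. Compare Sedgwick's criterion for Seifert fibered spaces [Se].

**Conventions.** We write $S^1=\mathbb R/\mathbb Z$. A *fibration* is a submersion from a compact manifold to $S^1$ that is also a submersion on the boundary. Its fibers may be disconnected. We use one standard fact about surgery repeatedly.

**(S)** Suppose a knot lies in a fiber, and the fiber gives it the framing $\delta$. Dehn surgery along a slope meeting $\delta$ once amounts to cutting along the fiber and regluing by a power of the Dehn twist about the knot. So the fibration extends over the new solid torus, with the same fiber.

## 2. Labyrinths in open books

Consider an open book with connected binding, page $P$ of positive genus, and monodromy $\psi$ fixing $\partial P$ pointwise. The manifold is $P\times[0,1]$ with $(x,1)\sim(\psi(x),0)$, and with $\{x\}\times[0,1]$ collapsed for each $x\in\partial P$. The pages $P_0$ and $P_{1/2}$ form a Heegaard surface $\Sigma$ with $\chi(\Sigma)=2\chi(P)$. Its handlebodies are $V=P\times[0,\frac12]$ and $W=P\times[\frac12,1]$.

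Give $P$ a hyperbolic metric with geodesic boundary. Its universal cover $\tilde P$ compactifies to a disk, so the boundary lines of $\tilde P$ are cyclically ordered. Fix one line $\ell$ and a generator $\tau$ of its stabilizer. Orient $\ell$ in the direction in which $\tau$ translates. The set $\mathcal E$ of the other boundary lines is linearly ordered, in such a way that:

**(O)** If disjoint arcs start at points $x<x'$ of $\ell$ and end on $e,e'\in\mathcal E$, then $e\le e'$.

We have $\tau e>e$, and each $\tau$-orbit is unbounded in both directions. The lift $\tilde\psi$ fixing $\ell$ pointwise preserves the order and commutes with $\tau$. It therefore has a translation number $c(\psi)\in\mathbb R$. For any $e\in\mathcal E$ and integers $m,k$,
$$\tilde\psi^m e\le\tau^k e\ \Longrightarrow\ m\,c(\psi)\le k,$$
and likewise with both inequalities reversed. Up to sign, $c(\psi)$ is the fractional Dehn twist coefficient of [HKM].

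**Lemma 2.1.** *Suppose a null-homotopic loop in $P$ is a concatenation of essential arcs, alternately red and blue. At each corner, lift the two arcs to start at a common point of $\ell$. Let the red lift end on $e$ and the blue lift on $e'$. Then $e\le e'$ at some corner, and $e\ge e'$ at some corner.*

*Proof.* Lift the loop to a closed loop in $\tilde P$. It visits a periodic sequence of boundary lines $\ell_i$. Suppose that $e>e'$ at every corner, or that $e<e'$ at every corner. Then any three consecutive lines are distinct. Because the colors alternate, the cyclic orientations of the triples $(\ell_i,\ell_{i+1},\ell_{i+2})$ alternate too.

Removing the closures of $\ell_i$ and $\ell_{i+1}$ from the boundary circle leaves two intervals. Let $I_i$ be the one containing $\ell_{i+2}$. Alternation says that $I_{i+1}$ does not contain $\ell_i$. Hence $I_{i+1}\subsetneq I_i$ for all $i$, contradicting periodicity. ∎

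**Proposition 2.2.** *If $|c(\psi)|>1$, then $\Sigma$ is strongly irreducible.*

*Proof.* Suppose $D\subset V$ and $E\subset W$ are disjoint compressing disks. Put $\partial D\cup\partial E$ in minimal position with the binding. The pages are $\pi_1$-injective in $V$ and $W$. So both curves meet the binding, which cuts them into essential arcs.

Say there are $m$ intersection points in total. List their lifts to $\ell$ in increasing order as $x_i$, so that $x_{i+m}=\tau x_i$. The arcs in $P_0$ and $P_{1/2}$ lift from $x_i$ to arcs ending on lines $e_i$ and $e_i'$ respectively. By (O), both sequences are nondecreasing.

The projection $V\to P$ is the identity on both pages. The projection $W\to P$ is $\psi^{-1}$ on $P_0$ and the identity on $P_{1/2}$. Lemma 2.1 applies to the projections of $\partial D$ and $\partial E$.

Suppose $c(\psi)>1$, so that $\tilde\psi e>\tau e$ for all $e$. Lemma 2.1 gives an index $j$ belonging to $E$ with $\tilde\psi^{-1}e_j\ge e_j'$. For $j<i<j+m$,
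$$e_i\ \ge\ e_j\ \ge\ \tilde\psi e'_j\ >\ \tau e'_j\ =\ e'_{j+m}\ \ge\ e'_i .$$
Thus $e_i>e_i'$ at every corner of $\partial D$, contradicting Lemma 2.1.

If $c(\psi)<-1$, choose $j$ belonging to $E$ with $\tilde\psi^{-1}e_j\le e'_j$. The same argument gives $e_i<e_i'$ for $j-m<i<j$, again a contradiction. ∎

We next give a local certificate for this hypothesis. Let $X$ be the exterior of the binding, with its fibration $p:X\to S^1$.

**Definition.** A *labyrinth* consists of coordinates $(z,\alpha)\in S^1\times S^1$ on $\partial X$ and an embedded rectangle $Q\subset X$ such that:

- **(L1)** On $\partial X$ we have $p=2z+\alpha+\omega(\alpha)$ for a smooth $\omega:S^1\to\mathbb R$. The meridian of the binding has class $\sigma=(2,-3)$.
- **(L2)** The left and right sides of $Q$ lie in $\partial X$. The left side lies in a circle $z=\mathrm{const}$, and a real lift of $p$ increases by $4$ along it from bottom to top.
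- **(L3)** The top and bottom sides of $Q$ are essential arcs in a page.

**Proposition 2.3.** *If an open book with connected binding has a labyrinth, its Heegaard surface is strongly irreducible.*

*Proof.* The page boundary has class $\lambda=(1,-2)$. Put $\delta=(1,0)=2\sigma-3\lambda$.

The universal cover of $X$ is $\tilde P\times\mathbb R$, where the second coordinate lifts $p$. The group $\pi_1\partial X$ stabilizes the plane $\ell\times\mathbb R$ and permutes the other boundary planes, which we identify with $\mathcal E$. We may choose $\tau$ so that $\lambda$ acts as $\tau$. Then $\sigma$ acts as $\tilde\psi^{\pm1}$.

Lift $Q$ so that its left side is on $\ell\times\mathbb R$. Its right side lies on some $e\in\mathcal E$. The bottom arc $q_0$ and top arc $q_1$ start at points $(z_0,\alpha_0)$ and $(z_0,\alpha_1)$ with $|\alpha_1-\alpha_0|<1$.

Since $p_*(\delta)=2$, the arcs $q_0$ and $\delta^{-2}q_1$ lie in the same lifted page. The line $\ell$ in that page is parametrized by $\alpha$. The map $\tau$ shifts $\alpha$ by $2$ in absolute value, while $\delta$ preserves $\alpha$. So $\delta^{-2}q_1$ starts between $\tau^{-1}q_0$ and $\tau q_0$. It is disjoint from both, because $Q$ is embedded. By (O),
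$$\tau^{-1}e\ \le\ \sigma^{-4}\tau^6e\ \le\ \tau e.$$
Hence $5/4\le|c(\psi)|\le7/4$, and Proposition 2.2 applies. ∎

## 3. The manifolds

Fix $N$ as in the theorem. The mapping torus of $\varphi:F\to F$ means $F\times\mathbb R$ modulo $(y,t+1)\sim(\varphi(y),t)$.

### 3.1 A genus two block

On the pair of pants
$$S=\{\zeta\in\mathbb C:\tfrac12\le|1-\zeta^2|\le2\},$$
define $g=\frac1{2\pi}\arg(1-\zeta^2):S\to S^1$. Join two copies $S_+,S_-$ of $S$ by the three annuli $\partial S\times[0,1]$, smoothing along the level curves of $g$. This gives a closed surface of genus two.

Extend $g$ to this surface. Each annulus has coordinates $(x,s)\in S^1\times[0,1]$ in which $g=\kappa x$. Here $\kappa=2$ on the outer annulus, whose core we call $a$. On the two inner annuli, with cores $b_1,b_2$, we have $\kappa=1$.

The imaginary axis meets $S$ in one arc. It doubles to a separating curve $\gamma_0$, on which $g=0$. The real axis contains two arcs joining the outer boundary of $S$ to the inner ones. They double to curves $c_1,c_2$, on which $g=\frac12$.

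Multiply the local real lift of $g$ by a cutoff function, so that $g$ vanishes near $0\in S_+$. It still vanishes on $\gamma_0$. Remove a small open disk about $0\in S_+$, and call the resulting surface $G$. Then $g=0$ near $\partial G$, and $\gamma_0$ becomes an arc cutting $G$ into two halves.

Let $w:G\to[0,1]$ be smooth, equal to $0$ on $S_+$ and $1$ on $S_-$, and a strictly monotone function of $s$ on each annulus. Let $\varphi_G$ be the identity off the annuli, and on them let
$$\varphi_G(x,s)=(x-2Nw/\kappa,\ s).$$
Then $g\circ\varphi_G=g-2Nw$. Therefore
$$h(y,t)=g(y)-2Nw(y)\,t$$
is a well-defined map from the mapping torus of $\varphi_G$ to $S^1$. It vanishes near the boundary.

### 3.2 A graph manifold and a link

On a torus with coordinates $(x,s)\in S^1\times S^1$, put
$$a'=\{s=\tfrac14\},\qquad b'=\{s=\tfrac34\},\qquad c'=\{x=\tfrac12\}.$$
Let $v(s)\in[0,1]$ be smooth and locally constant outside thin annuli about $a'$ and $b'$, with $v(0)=0$ and $v(\frac12)=1$.

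Replace small disks about $(0,0)$ and $(0,\frac12)$ by identically oriented copies $G_A$ and $G_B$ of $G$. The resulting surface $F$ has genus $5$. Define $\varphi_0:F\to F$ to be $\varphi_G$ on each block and $(x,s)\mapsto(x+Nv(s),s)$ elsewhere. This is a product of powers of Dehn twists, with all exponents at least $N$ in absolute value, along the multicurve
$$J=a'\cup b'\cup(\text{both copies of }a\cup b_1\cup b_2).$$

Join one half of $G_A$ to one half of $G_B$ by a thin band along $\{0\}\times[0,\frac12]$. Call the resulting subsurface $R$. Its boundary $\gamma$ consists of the two copies of the arc $\gamma_0$ and the two sides of the band. Define the multicurve
$$L=\gamma\cup c'\cup(\text{both copies of }c_1\cup c_2).$$

Let $M_0$ be the mapping torus of $\varphi_0$, and regard $L$ as a link in $F\times\{0\}$. Let $A,B\subset M_0$ be the mapping tori of the two blocks. Extend their maps $h$ by zero to get $h_A,h_B:M_0\to S^1$.

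Pull $x$ and $v$ back to $F$ by smoothly collapsing the two blocks to points. Then
$$\xi=x+Nvt:M_0\to S^1$$
is well defined. It equals $0$ on $A$ and $Nt$ on $B$.

For each component of $L$, let $\lambda$ be the framing given by $F$ and let $\mu$ be the meridian. Orient all the pairs $(\lambda,\mu)$ with the same handedness. The next lemma fixes which one.

**Lemma 3.1.** *One choice of handedness has the following property. Near a component $c$ of $L$, let*
$$f=u(t)+\epsilon_Ah_A+\epsilon_Bh_B,\qquad \epsilon_A,\epsilon_B\in\{0,1\},\quad 0<u'<1.$$
*Then $f$ is a submersion near $c$ and is constant on $c$. Its level surface gives $c$ the framing $\lambda$ if $c\neq\gamma$, and the framing $\lambda+(\epsilon_A+\epsilon_B)\mu$ if $c=\gamma$.*

*Proof.* Constancy is clear. Call a block *active* if its $\epsilon$ is $1$. Let $\nu$ be a normal field to $c$ in $F$. Along $c$, the vector $(df(\nu),df(\partial_t))$ equals
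$$\bigl(dg(\nu),\ u'-2Nw\bigr)$$
in an active block, and equals $(0,u')$ elsewhere. The second entry vanishes exactly once each time $c$ crosses an annulus of an active block. The first entry is nonzero there. So $f$ is a submersion, and the two framings differ by the winding number of this vector.

In a block, take $\nu=\partial/\partial\operatorname{Im}\zeta$ along $c_i$. Then $dg(\nu)$ has the same sign at both crossings, so the winding number is zero. The curve $c'$ meets no block.

Along $\gamma_0$, take $\nu=\partial/\partial\operatorname{Re}\zeta$. Then $dg(\nu)$ has opposite signs at the two crossings $\zeta=\pm i$. So each active block contributes one full turn to the framing of $\gamma$. The blocks are identically oriented, so these turns have the same handedness. We declare it positive. ∎

**Definition of $M$.** Perform Dehn surgery on every component of $L\subset M_0$ along the slope
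$$\sigma=\mu+2\lambda .$$

The point of this slope is that it meets both $\lambda$ and $\lambda+\mu$ once, but meets $\lambda+2\mu$ three times. Thus (S) applies unless $\gamma$ passes through two active blocks.

The maps $t$ and $\xi$ are null-homotopic on a tubular neighborhood of $L$, so they extend to $M$. By (S), we may take $t:M\to S^1$ to be a fibration. Its monodromy is $\varphi=\varphi_0\Psi$, where $\Psi=\bigl(\prod_{c\subset L}T_c\bigr)^{\pm2}$ and $T_c$ is the right Dehn twist.

**Lemma 3.2.** *$M$ is hyperbolic. As $N$ varies, infinitely many distinct manifolds arise.*

*Proof.* Cutting $F$ along $J$ gives two pairs of pants and two five-holed spheres. In each pair of pants, $L$ consists of three essential arcs, which cut it into disks. In each five-holed sphere, $L$ consists of two arcs from $a$ to $a'$, one from $a$ to each $b_i$, and one from $a'$ to $b'$. These arcs are essential and connect all five boundary circles, so they too cut the piece into disks. Hence $J$ and $L$ are in minimal position and fill $F$. Each component of $L$ meets $J$ at least twice, and each component of $J$ meets $L$.

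For a product $T=\prod T_{d_j}^{n_j}$ of twists about disjoint, nonisotopic curves, and any curves $\beta,\beta'$,
$$i(T\beta,\beta')+i(\beta,\beta')\ \ge\ \sum_j(|n_j|-2)\,i(\beta,d_j)\,i(d_j,\beta')$$
by [Iv, Lemma 4.2]. If all $n_j$ have the same sign, then $|n_j|-2$ may be replaced by $|n_j|$ [FM, Proposition 3.4].

For an essential curve $\beta$, put $x_m=i(\varphi^m\beta,J)$ and $y_m=i(\varphi^m\beta,L)$. Apply the inequalities to $\Psi$ and to $\varphi_0^{-1}$. Since $\varphi_0$ fixes $J$ and $\Psi$ fixes $L$, we get
$$x_{m+1}+x_m\ge4y_m,\qquad y_m+y_{m+1}\ge(N-2)\,x_{m+1}.$$

Suppose $\beta$ has a finite orbit. Summing over a period gives $\sum x_m\ge2\sum y_m\ge2\sum x_m$. Then all the terms vanish, which is impossible because $J\cup L$ fills. So $\varphi$ is pseudo-Anosov, and $M$ is hyperbolic by Thurston's theorem [Th1].

Let $\rho$ be the stretch factor. Both $x_m/\rho^m$ and $y_m/\rho^m$ have positive limits, so the inequalities give $(1+\rho)^2\ge4(N-2)\rho$. Hence $\rho\to\infty$ with $N$. A closed hyperbolic 3-manifold has only finitely many fibrations with fiber of genus $5$, up to isotopy [Th2]. This proves the second claim. ∎

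## 4. Abelian covers: proof of part 1

Let $n\ge3$ be prime to $N$. The map $(\xi,t)$ induces surjections of $\pi_1M_0$ and $\pi_1M$ onto $\mathbb Z^2$. Reducing modulo $n$ gives regular covers $\tilde M_0\to M_0$ and $M_n\to M$. Each component of $L$ lifts homeomorphically. The manifold $M_n$ is obtained from $\tilde M_0$ by $\sigma$-surgery on all these lifts.

### Step 1. A fibration that survives all the surgeries but one

The set
$$K=(F\setminus c')\times(-\tfrac14,\tfrac14)\subset M_0$$
contains $R$, and $(\xi,t)_*$ vanishes on $\pi_1K$. Fix a homeomorphic lift $\tilde K$ of $K$, and let $\tilde\gamma$ be the lift of $\gamma$ in it. Lift $t$ to $\tilde t:\tilde M_0\to\mathbb R/n\mathbb Z$, with $\tilde t=0$ on $\tilde\gamma$.

Exactly one component $\tilde A$ of the preimage of $A$ meets $\tilde K$. The same holds for one component $\tilde B$ of the preimage of $B$. Their stabilizers in $(\mathbb Z/n)^2$ are generated by $(0,1)$ and $(N,1)$ respectively. These subgroups intersect trivially, because $n$ is prime to $N$. Consequently:

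> $\tilde\gamma$ is the only lift of $\gamma$ that meets both $\tilde A$ and $\tilde B$.

Choose a diffeomorphism $u:\mathbb R/n\mathbb Z\to S^1$ with $0<u'\le\frac13$ and with $u(t)=t/3$ for $|t|\le\frac14$. When $n=3$, this forces $u(t)=t/3$ everywhere. Let $\tilde h$ be the pullback of $h$ on $\tilde A\cup\tilde B$, extended by zero. Define
$$f=u(\tilde t)+\tilde h:\tilde M_0\to S^1.$$
Over the annuli of the blocks in $\tilde A\cup\tilde B$ we have $\partial_xf=\kappa\neq0$. Everywhere else, $\partial_tf$ is $u'$ or $u'-2N$, which is nonzero. So $f$ is a fibration.

We compare its fiber with a fiber of $\tilde t$. The latter covers $F$ with degree $n$, so it has $-\chi=8n$. It meets each of $\tilde A$ and $\tilde B$ in one copy of $G$. Corresponding fibers of $f$ and $\tilde t$ agree outside $\tilde A\cup\tilde B$. Inside each of these two pieces, the fiber of $f$ covers $S_+\cap G$ once, covers $S_-$ with degree $2Nn-1$, and otherwise consists of annuli. Therefore
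$$-\chi(\text{fiber of }f)=8n+2(2Nn-2).\tag{1}$$

By Lemma 3.1, the fibers of $f$ give every lifted component of $L$ other than $\tilde\gamma$ the framing $\lambda$ or $\lambda+\mu$. Perform the surgeries on all these components. By (S), $f$ extends to a fibration of the resulting manifold $Y_n$, and (1) still holds. Only the surgery on $\tilde\gamma$ remains.

### Step 2. Local data

On $\tilde K$, the map $f$ is the lift of
$$f_0=t/3+h_A+h_B:K\to S^1,$$
which does not depend on $n$. We make the following choices in $K$, independently of $n$.

*An arc.* Choose an embedded arc $\eta\subset F\setminus(G_A\cup G_B\cup c')$ that meets $R$ only at its endpoints. It leaves one side of the band, runs once around a curve parallel to $c'$, and returns alongside itself. Together with a short subarc of $\gamma$, it forms a loop homotopic to $c'$.

*Coordinates.* Choose a thin tubular neighborhood $U=S^1\times D^2$ of $\gamma$ on which $f_0$ is a linear function of the $D^2$ coordinate. On $\partial U$ we then have coordinates $(z,\alpha)$ with $f_0=\varepsilon\sin2\pi\alpha$ and $\mu=(0,1)$. The class $(1,0)$ is the framing given by $f_0$, which is $\lambda+2\mu$ by Lemma 3.1. Hence
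$$\lambda=(1,-2),\qquad \sigma=(2,-3).$$
Near $\eta$ we have $f_0=t/3$. So we may arrange that, for small $\varepsilon'>0$, the two ends of the strip
$$Q_0=(\eta\times[-\varepsilon',\varepsilon'])\setminus\operatorname{int}U$$
lie in circles $z=\mathrm{const}$.

*A map dual to $R$.* Push the interior of $R$ slightly off $F\times\{0\}$, so that it misses $L\setminus\gamma$. It meets $\partial U$ in one curve of slope $\lambda$. Collapsing the complement of a product neighborhood of this surface gives a smooth map
$$r:K\setminus\operatorname{int}U\to S^1.$$
It is zero outside a compact set disjoint from $L\setminus\gamma$. With the appropriate coorientation, $r|\partial U$ is homotopic to $2z+\alpha$. After a homotopy in a collar, we may assume $r=2z+\alpha$ on $\partial U$.

Take the surgery neighborhoods of $L\setminus\gamma$ to be disjoint from $U$, $Q_0$ and the support of $r$.

### Step 3. The open book

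Let $X\subset Y_n$ be the complement of the interior of the lift of $U$ around $\tilde\gamma$. Transfer $r$ to $\tilde K$, and extend it by zero. For a positive integer $k$, put
$$p=kf+r:X\to S^1.$$
Off the support of $r$, this is a submersion. On that compact set, $dp=k\,df_0+dr$, which is nonzero once $k$ exceeds a bound independent of $n$. On $\partial X$,
$$p=2z+\alpha+k\varepsilon\sin2\pi\alpha.$$
So $p$ is a fibration, and $p_*(\sigma)=1$. Its fiber $P$ is therefore connected, with a single boundary curve that meets $\sigma$ once. Since $M_n$ is the $\sigma$-filling of $X$, we have an open book on $M_n$ with connected binding. It satisfies (L1).

The maps $p$ and $kf$ agree outside a fixed compact part of $\tilde K$, on which both are independent of $n$. By (1),
$$-\chi(P)=k(4N+8)\,n+C_k,\tag{2}$$
where $C_k$ does not depend on $n$.

### Step 4. The labyrinth

On the strip $Q_0$, fix a real lift of $r$. Then $p$ lifts to $kt/3+r$. Parametrize $Q_0$ as a product with second coordinate $t$. For large $k$, this function increases strictly with $t$, from below $-2$ to above $2$. The region
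$$Q=\{-2\le kt/3+r\le2\}\subset Q_0$$
is then a rectangle. Its lift to $\tilde K$ satisfies (L2), and its top and bottom sides lie in one page.

It remains to show that these two arcs are essential. We prove the stronger statement:

**(E)** *Neither arc is homotopic rel endpoints into $\partial U$ within $M$.*

Each arc closes up, by a path in $\partial U$, to a loop freely homotopic to $c'\times\{\frac12\}$. The image of $\pi_1\partial U$ in $\pi_1M$ is generated by $\lambda$, which is freely homotopic to $\gamma\times\{\frac12\}$. If (E) failed, $c'$ would be conjugate in $\pi_1M$ to a power of $\gamma$.

But $F\times\{\frac12\}$ is a fiber of $M$, so $\pi_1F$ injects and its commutator subgroup is normal in $\pi_1M$. This subgroup contains the separating curve $\gamma$ and does not contain the nonseparating curve $c'$. That proves (E), and hence (L3).

Fix one sufficiently large $k$ for all $n$. By Proposition 2.3, the Heegaard surface of the open book is strongly irreducible. By (2),
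$$\chi_-^{sh}(M_n)\le-2\chi(P)\le Cn.$$
This proves part 1. ∎

## 5. Logarithmic growth: proof of part 2

We start with the open book on $M_3$. To it we attach a chain of fibered covers whose degrees grow exponentially while their fibers have bounded Euler characteristic.

**Two surfaces.** Take $n=3$. Choose components $A'\ne\tilde A$ and $B'\ne\tilde B$ of the preimages of $A$ and $B$. They miss $\tilde K$.

On $L$, the map $h$ takes only the values $0$ and $\frac12$. So a regular level of $h$ near $\frac14$ is a closed surface, which we may assume misses the surgery neighborhoods. The loop $b_1\times\{\frac12\}$ has nonzero algebraic intersection with this level.

Hence the preimage of the level in $A'$ has a component $T_1$ with nonzero algebraic intersection with a loop in $A'$ that misses the surgery neighborhoods. Choose $T_2\subset B'$ in the same way. The disjoint surfaces $T_1,T_2$ are then independent in $H_2(M_3;\mathbb Q)$, so their complement in $M_3$ is connected.

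**Closed forms.** Pull $\theta=N\,dt$ and $d\xi$ back from $M$ to $M_3$. Both forms are closed with integer periods, and $\theta$ is nowhere zero. We have $d\xi=0$ near $T_1$ and $d\xi=\theta$ near $T_2$. So
$$\theta(s_1,s_2)=s_1\theta+(s_2-s_1)\,d\xi$$
equals $s_i\theta$ near $T_i$.

Choose an integer $\Lambda$ so large that:

- $s\theta\pm d\xi$ is nowhere zero for all $s\ge\Lambda$;
- $k=6N\Lambda$ is large enough for Section 4.

Use this $k$ for the open book $p$ on $M_3$. Near $T_1$ we have $dp=k\,dt/3=2\Lambda\theta$.

Define a decreasing sequence by
$$s_{q\Lambda+i}=2^{-q}(2\Lambda-i)\qquad(q\ge0,\ 0\le i\le\Lambda).$$
Put $\theta_0=dp$, and for $m\ge1$ put
$$\theta_m=\begin{cases}\theta(s_{m-1},s_m)&m\text{ odd},\\ \theta(s_m,s_{m-1})&m\text{ even}.\end{cases}$$
Write $T(m)=T_1$ for odd $m$ and $T(m)=T_2$ for even $m$. Then
$$\theta_{m-1}=\theta_m\quad\text{near }T(m).\tag{3}$$

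**The pieces.** Let $Z_0=M_3$ and $p_0=p$. For $m\ge1$, let $Z_m\to M_3$ be the connected finite cover corresponding to the kernel of the period map $\int\theta_m:\pi_1M_3\to\mathbb R/\mathbb Z$. On $Z_m$, the form $\theta_m$ is the differential of a fibration $p_m:Z_m\to S^1$.

Write $m=q\Lambda+i$ with $1\le i\le\Lambda$. Then $2^q\theta_m$ is one of the finitely many forms $s\theta\pm d\xi$ with $s$ an integer and $\Lambda\le s\le2\Lambda$. So $2^q\theta_m=d\Phi$, where $\Phi$ belongs to a fixed finite list of fibrations of $M_3$. We can identify $Z_m$ with a component of
$$\{(y,z)\in M_3\times S^1:\Phi(y)=2^qz\},$$
and $p_m$ with $z$. This has two consequences.

- A fiber of $p_m$ is a union of components of a fiber of $\Phi$. Its Euler characteristic is therefore bounded independently of $m$.
- The degree of $Z_m\to M_3$ is at least $2^q/b$, where $b$ is the largest divisibility of the cohomology classes in the list.

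**Gluing.** For each $m\ge1$, choose one component of the preimage of $T(m)$ in $Z_{m-1}$ and one in $Z_m$. By (3), both are the cover of $T(m)$ given by the kernel of the same period map. Identify their collars as covers. Adding constants to $p_1,p_2,\dots$ in turn, we make $p_{m-1}$ and $p_m$ agree on these collars.

Fix $q$. For each $1\le m\le(q+1)\Lambda$, cut $Z_{m-1}$ and $Z_m$ along the two chosen surfaces and reglue crosswise. The result is a finite cover $M'\to M_3$.

This cover is connected. Indeed, $M_3$ contains loops that cross one of $T_1,T_2$ exactly once and miss the other. The preimages of these loops show that each $Z_m$ stays connected when cut along one component over $T_1$ and one over $T_2$.

The maps $p_m$ fit together to give an open book on $M'$. Its only binding component is the one in $Z_0$, because the other $p_m$ are fibrations of closed manifolds.

The torus $\partial X$ and the rectangle $Q$ in $Z_0$ miss $T_1$, so (L1) and (L2) still hold. Condition (L3) follows from (E), since $M'$ covers $M$. By Proposition 2.3, the Heegaard surface of this open book is strongly irreducible.

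A generic page is obtained from the fibers of the $p_m$ by cutting and regluing along circles. This does not change the total Euler characteristic. So there is a constant $C'$, independent of $q$, with
$$\chi_-^{sh}(M')\le C'(q+1),\qquad \deg(M'\to M)\ge2^q/b.$$
Letting $q\to\infty$ proves part 2. Together with Lemma 3.2, this completes the proof of the theorem. ∎
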